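\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\qed}{\hfill$\Box$\medskip}
\begin{document}

\begin{center}
{\large\bf Branching Random Walks in Space-Time Random Environment:\\
the Normalized Population and the Infinite-Volume Polymer\\ in Every Dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
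We consider branching random walks on $\Z^d$ whose offspring laws are i.i.d.\ in time and space, with log-normal means, in the phase where the associated directed polymer is localized. We prove, in every dimension, that the polymer has exactly one Busemann function for each direction in this phase, and that it is a function of the environment. The finite-volume polymer measures converge in probability, along a set of times of density one, to the corresponding measure on infinite paths. No regularity of the directional free energy is assumed. We deduce a Kesten--Stigum theorem: the total population and the population at the origin, divided by their quenched means, converge along such a set of times to a common limit, which is positive exactly on survival.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Particles walk on $\Z^d$ and reproduce at every step, with offspring laws drawn independently at all time-space sites. This is the branching random walk in random environment (BRWRE). Let $B_t$ be the population at time $t$, and $Z_t$ the mean of $|B_t|$ given the environment. Then $Z_t$ is the partition function of a directed polymer in random environment (DPRE), and it has a deterministic exponential growth rate $\Psi$. Comets and Yoshida \cite{CY11} proved that for $\Psi>0$ the population can survive, and that it then grows at rate $\Psi$ as well. Their conjecture of extinction at $\Psi=0$ was proved by Garet and Marchand \cite{GM13}.

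For classical branching processes one knows much more than the exponential rate, and it is natural to ask:
\begin{equation}\label{Q1}
\mbox{Does $|B_t|/Z_t$ have a limit which is positive on survival?}
\end{equation}
In \cite{CY11} this is answered only in the regular growth phase, and the analogue for the population at one site is regarded as out of reach. The difficulty lies in the polymer. Conditioning on the first few generations, one sees that (\ref{Q1}) leads to a second question:
\begin{equation}\label{Q2}
\mbox{Does the ratio of the mean progenies of two particles converge?}
\end{equation}
The logarithms of such limits are called Busemann functions. Question (\ref{Q2}) asks whether the polymer measure has an infinite-volume limit.

We answer both questions, for log-normal means and along times of density one, in every dimension and in the whole localized phase. The heart of the matter is a uniqueness theorem for Busemann functions.

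{\bf Notations.} $\N=\{0,1,\dots\}$, $\N^*=\N\setminus\{0\}$, and $|\cdot|$ is the $\ell^1$ norm or the cardinality. A measure and its integral share one symbol, and $P[X:A]=P[X{\bf 1}_A]$. Constants $c,C\in(0,\infty)$ may change from line to line.

\subsection{Backgrounds}

Question (\ref{Q1}) was settled by Kesten and Stigum \cite{KS66} for the Galton--Watson process, and by Athreya and Karlin \cite{AK71} for environments depending on time only. Biggins \cite{Big79} treated local populations of homogeneous branching random walks.

At weak disorder, (\ref{Q2}) is answered by martingale convergence \cite{CY06}. Junk and Lacoin proved that weak disorder holds whenever the quenched and annealed free energies agree \cite{JL24,JL25}, and they established a local limit theorem in that phase \cite{JL26}. What remains is the localized phase. It contains every non-trivial environment when $d=1,2$ \cite{CV06,Lac10}.

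In the localized phase, the results known to us on (\ref{Q2}) concern $d=1$. They cover the log-gamma polymer \cite{GRSY15}, a shear-invariant model in continuous space \cite{BL19}, and general weights under differentiability hypotheses on the free energy \cite{JR20}. Differentiability was recently proved for planar zero-temperature models \cite{OAI26,JRS26}. The proofs of the Busemann limits rely on the ordering of paths in the plane. In higher dimension, generalized Busemann functions have been constructed as weak limits on an enlarged probability space \cite{GJR25}, in the spirit of \cite{DH14}. That construction does not show that they are unique, or that the environment determines them. Uniqueness in all dimensions is the lattice form of the ``one force, one solution'' conjecture of Bakhtin and Khanin \cite{BK18}. To our knowledge it was open in the localized phase for every $d\ge2$.

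\subsection{Branching random walks in random environment (BRWRE)}

Under a probability $Q$, let ${\bf q}=(q_{t,x})_{(t,x)\in\Z\times\Z^d}$ be i.i.d.\ probability measures on $\N$. Negative times serve only in the proofs. Given ${\bf q}$, the law $P^{\bf q}$ is as follows.
\begin{itemize}
\item The process starts from a single particle at $(0,0)$.
\item Independently of the others, a particle at $(t,x)$ picks a uniform neighbor $y$ of $x$ and an independent integer $k$ with law $q_{t,x}$. It is replaced by $k$ particles at $(t+1,y)$.
\end{itemize}
We put $P=\int Q(d{\bf q})P^{\bf q}$. The set of particles at $(t,x)$ is $B_{t,x}$, and survival means that $B_t\ne\emptyset$ for all $t$. Let $m_{t,x}$ and $m^{(2)}_{t,x}$ be the first two moments of $q_{t,x}$, and $m=Q[m_{0,0}]$. Throughout, we assume that
\begin{equation}\label{gauss}
\omega_{t,x}=\ln m_{t,x}\ \mbox{ is Gaussian, with variance }\beta^2>0 .
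\end{equation}

\subsection{The associated directed polymers in random environment}

The weight of a nearest neighbor path $(\gamma_t)_{a\le t\le b}$ is $\prod_{t=a}^{b-1}(m_{t,\gamma_t}/2d)$. For time-space sites $z,z'$, let $Z(z,z')$ be the total weight of the paths from $z$ to $z'$. It is positive exactly when $z'-z$ belongs to
$$\cC=\{(n,y)\in\N\times\Z^d\,;\ n-|y|\in2\N\}.$$
We have $Z_{t,x}:=Z(0,(t,x))=P^{\bf q}[|B_{t,x}|]$ and $Z_t=\sum_xZ_{t,x}$. For $\alpha\in\R^d$, set
$$Z^\alpha(z,t)=\sum_yZ(z,(t,y))e^{\alpha\cdot y},\qquad
\lambda(\alpha)=\ln m+\ln\Big(\frac1{2d}\sum_{|e|=1}e^{\alpha\cdot e}\Big).$$
The polymer measure $\mu_t^\alpha$ gives to a path of length $t$ from the origin a probability proportional to its weight times $e^{\alpha\cdot\gamma_t}$. Let $\Delta=\{\theta\in\R^d;|\theta|\le1\}$, and let $I_S$ be the rate function of the simple random walk.

\begin{proposition}\label{psi}
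There is a continuous concave function $\psi$ on $\Delta$, the directional free energy, such that $Q[\ln Z_{t,x}]\le t\psi(x/t)$, with equality up to $o(t)$ uniformly in $(t,x)\in\cC$, $|x|\le t/2$. Moreover,
$$\Psi(\alpha):=\lim_t\frac1tQ[\ln Z^\alpha(0,t)]=\max_{\theta\in\Delta}\{\psi(\theta)+\alpha\cdot\theta\}\le\lambda(\alpha).$$
\end{proposition}
See \cite{CH04,RS14}; the uniformity follows from superadditivity, by approximation with finitely many rational directions. We have $\Psi=\Psi(0)=\psi(0)$. We call an interior point $\theta$ of $\Delta$ {\it localized} if
\begin{equation}\label{loc}
\psi(\theta)<\ln m-I_S(\theta).
\end{equation}
For $\theta=0$ this reads $\Psi<\ln m$. All interior points are localized when $\beta$ is large, because $\Psi\le Q[\omega_{0,0}]+\beta\sqrt{2\ln(2d)}$.

\section{The results}

\subsection{The limit of the normalized population}

\begin{theorem}\label{KS}{\bf(Kesten--Stigum theorem)}
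Suppose that $0<\Psi<\ln m$ and $Q[(\ln^+m^{(2)}_{0,0})^{d+1}]<\infty$. There are a random variable $W$ and a deterministic set $\cT\subset\N$ of density one such that:
\begin{description}
\item[a)] In $L^1(P)$,
$$\lim_{t\to\infty,\ t\in\cT}\frac{|B_t|}{Z_t}=\lim_{t\to\infty,\ t\in\cT\cap2\N}\frac{|B_{t,0}|}{Z_{t,0}}=W .$$
\item[b)] $P^{\bf q}[W]=1$, $Q$-a.s., and $\{W>0\}=\{\mbox{\rm survival}\}$, $P$-a.s.
\end{description}
\end{theorem}

Neither ratio in a) is a martingale. The variable $W$ is the almost sure limit of the $P^{\bf q}$-martingale $\sum_x|B_{t,x}|U(t,x)$, where $U$ is the field constructed next, for $\theta=0$.

\subsection{The polymer in infinite volume}

\begin{definition}\rm
A {\it solution} is a random field $U:\cC\to(0,\infty)$, defined on any extension of the probability space of $\omega$, such that $U(0)=1$,
$$U(t,x)=\frac{m_{t,x}}{2d}\sum_{|e|=1}U(t+1,x+e),\qquad(t,x)\in\cC,$$
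and, for each $n$, the family of ratios $U(n,x)/U(n,y)$ is independent of $(\omega_{t,\cdot})_{0\le t<n}$.
\end{definition}
We keep the letter $Q$ for the extension. A solution defines a Markovian measure $\mu^U$ on infinite paths, under which the probability of $(\gamma_t)_{t\le n}$ is its weight times $U(n,\gamma_n)$. The associated Busemann function is $-\ln U$.

\begin{theorem}\label{main}{\bf(existence, uniqueness and convergence)}
Let $d\ge1$ and let $\theta$ be localized. Then $\psi$ is differentiable at $\theta$, and the following hold with $\alpha=-\nabla\psi(\theta)$.
\begin{description}
\item[a)] There is a solution $U$ such that
\begin{equation}\label{slope}
Q[\ln U(n,y)]=\alpha\cdot y-n\Psi(\alpha),\qquad(n,y)\in\cC .
\end{equation}
Any two such solutions coincide a.s. The field $U$ is a function of $\omega$, and $U(z+\cdot)/U(z)$ is the same function of the environment shifted by $z$.
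\item[b)] There is a deterministic set $\cT\subset\N$ of density one such that, for all $z\in\cC$,
$$\lim_{t\to\infty,\ t\in\cT}\frac{Z^\alpha(z,t)}{Z^\alpha(0,t)}=U(z)\quad\mbox{in $Q$-probability.}$$
Hence $\mu^\alpha_t\to\mu^U$ weakly, in $Q$-probability, along $\cT$.
\item[c)] $Q$-a.s., for all $z,z'\in\cC$, the total variation distance between the laws of $\gamma_n$ under $\mu^U(\,\cdot\,|\,z\in\gamma)$ and $\mu^U(\,\cdot\,|\,z'\in\gamma)$ tends to $0$ as $n\to\infty$.
\end{description}
\end{theorem}

{\bf Remarks: 1)} Take $\theta=\alpha=0$. If $\Psi=\ln m$, the ratios in b) converge by \cite{JL25}. So the usual polymer measure has an infinite-volume limit, in the sense of b), for all $d$ and all $\beta$.

{\bf 2)} We do not prove that $\cT$ can be taken equal to $\N$. The proof gives b) along every sequence of times for which $Q[\ln Z^\alpha(0,t)-\ln Z^\alpha(0,t-n)]\to n\Psi(\alpha)$ for each $n$.

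{\bf 3)} Assumption (\ref{gauss}) is used in an essential way in Lemma \ref{large}, through Ehrhard's inequality. Other laws are not treated here.

{\bf 4)} The proof of uniqueness has three steps. In section \ref{s:boost} we raise the weights along a long polymer, at random places, so that the free energy gains a power of the length at a logarithmic cost in entropy. In section \ref{s:good} we deduce that, for suitable distant points $v$ and with probability bounded below, $\ln Z(0,v)$ exceeds its linear approximation by a large multiple of its mean shortfall. In section \ref{s:uniq} we show that, on this event, every solution is forced to follow the polymer aimed at $v$.

\section{Preliminaries}

\subsection{Normalized free energies}

From here to the end of section \ref{s:uniq} we fix $\alpha$ such that
\begin{equation}\label{gap}
\Psi(\alpha)<\lambda(\alpha).
\end{equation}
For $z'-z=v=(n,y)\in\cC$, let
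$$L(z,z')=\ln Z(z,z')+\alpha\cdot y-n\Psi(\alpha),\qquad L(v)=L(0,v),\qquad\delta(v)=Q[L(v)^-].$$
We write $n(v)=n$. The function $L$ is superadditive, and it is convex and increasing in $\omega$. Thus $\delta$ is subadditive on $\cC$. Since $Q[L(v)]\le0$, we also have $Q[L(v)^+]\le\delta(v)$. For $\kappa\ge0$, define
$$\ph(\kappa)=\sup_{v\in\cC\setminus\{0\}}\frac1{n(v)}\ln Q[e^{\kappa L(v)}].$$
This function is finite and convex, and $\ph(0)=0$.

Given a path $\gamma$ and an interval $I=[a,b]$, let $\mu^I$ be the probability on paths from $(a,\gamma_a)$ to $(b,\gamma_b)$ which is proportional to the weight. We write $\mu^I(\gamma)$ for the mass of $\gamma|_I$, and $\mu^I(\gamma_t)$ for the probability of visiting $(t,\gamma_t)$. The {\it configuration on $I$} consists of $(\omega_{a+t,\gamma_a+x})_{0\le t<b-a,\,x\in\Z^d}$ and $(\gamma_{a+t}-\gamma_a)_{0\le t\le b-a}$. On configurations of length $n$ we use the reference measure
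$$\M_n(d\omega,\gamma)=Q(d\omega)\,\mu^{[0,n]}(\gamma),$$
which gives mass one to each endpoint $\gamma_n$.

\subsection{The environment seen from a long polymer}

The next two statements are proved in the Appendix.

\begin{proposition}\label{spine}
There is a law $\hQ$ for an environment $\omega$ and a two-sided path $\gamma$ with $\gamma_0=0$, invariant under recentering at $(1,\gamma_1)$, with the following properties.
\begin{description}
\item[a)] Given $\omega$ and the path outside $(a,b)$, both seen from $(a,\gamma_a)$, the path on $[a,b]$ has law $\mu^{[a,b]}$.
\item[b)] The law of $(\omega_{t,\cdot})_{0\le t<n}$ has relative entropy at most $C\ln(2n)$ with respect to $Q$. Moreover, $\hQ[L((n,\gamma_n))]\ge-C\ln(2n)$.
\item[c)] There is $p_0>0$ such that, for every $\e>0$, one can find $\eta\in(0,1)$, integers $0\le t_0<k_0$ and an event $\cG$ of the configuration on $[0,k_0]$, with
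$$\hQ(\cG)\ge p_0,\qquad\hQ\big(\cG,\ \mu^I(\gamma_{t_0})<\eta\big)\le\e\quad\mbox{for all }I\supset[0,k_0].$$
\end{description}
\end{proposition}

By a) and b), the configuration on $[0,n]$ has a density $\rho_n$ with respect to $\M_n$, and
\begin{equation}\label{rho}
\hQ[\ln\rho_n]\le C\ln(2n).
\end{equation}
At most scales, this density hardly depends on the middle of the environment:

\begin{lemma}\label{middle}
There is a function $H$ on $\N^*$ with $0\le H(k)\le H(4k)\le C\ln(2k)$, and for each $k$ a function $\Theta_k$ of the configuration on $[0,5k]$ which does not depend on $(\omega_{t,\cdot})_{2k\le t<3k}$, such that
$$\hQ\big[|\ln\rho_{5k}-\Theta_k|\big]\le H(4k)-H(k)+8 .$$
\end{lemma}

\section{Proofs}

\subsection{Raising the weights along the polymer}\label{s:boost}

\begin{proposition}\label{poly}
There is $C$ such that $\ph(\kappa)\ge\kappa^C$ for all small $\kappa>0$.
\end{proposition}

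The idea is a dichotomy. If a modification of the environment cannot be detected, Lemma \ref{middle} shows that it is cheap. If it can be detected, then performing it at a random time lowers its cost. The freedom to choose the time of a favorable event is also exploited, in a different way, in \cite{JL24}. Selecting scales by small increments of entropy is a familiar device, see e.g.\ \cite{BDKY15}.

\begin{definition}\rm
A {\it boost} of length $n$ is a pair $(s,\Gamma)\in\{0,1\}^n\times[0,\infty]$, drawn from a probability kernel depending on the configuration on $[0,n]$, such that
\begin{equation}\label{boost}
\M_n[e^{-\Gamma}f(\omega',\gamma)]\le\M_n[f]\quad\mbox{for all }f\ge0,\qquad\mbox{where }\ \omega'_{t,x}=\omega_{t,x}+s_t{\bf 1}\{x=\gamma_t\}.
\end{equation}
We call $\Gamma$ the {\it cost}, and require that $\hQ[\Gamma]<\infty$.
\end{definition}
Integrals include the auxiliary randomness. By recentering, a boost can be applied on any interval of length $n$.

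\begin{lemma}\label{ops}
Each of the following operations produces a boost.
\begin{description}
\item[a)] {\rm(Choice)} Select one of two boosts by any rule, and add $\ln2$ to its cost.
\item[b)] {\rm(Mixing)} Given boosts $(s^j,\Gamma^j)_{j\le J}$, and functions $\pi_j>0$ of the configuration with $\sum_j\pi_j\le1$, pick $j$ uniformly and use $s^j$, with cost $(\Gamma^j-\ln(J\pi_j(\omega',\gamma)))^+$.
\item[c)] {\rm(Repricing)} Keep $s$ and use the cost $\ln^+(\rho'(\omega',\gamma)/\rho_n(\omega,\gamma))$, where $\rho'$ is the $\M_n$-density of the law of $(\omega',\gamma)$ under $\hQ$. (This cost need not be integrable; we only use it within a minimum.)
\item[d)] {\rm(Insertion)} Apply boosts on one or two non-overlapping subintervals of $[0,n]$. The cost is the sum of their costs and of a non-negative term, whose $\hQ$-mean is at most $4$ per subinterval.
\end{description}
\end{lemma}
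Proof: For a), add the two inequalities (\ref{boost}). For b), apply (\ref{boost}) to $\pi_jf$ and sum over $j$. In c), the density $\rho'$ exists by (\ref{boost}), and with the new cost the left side of (\ref{boost}) is at most $\hQ[(f/\rho')(\omega',\gamma)]\le\M_n[f]$.

For d), call {\it pins} the positions of $\gamma$ at the endpoints of the subintervals. Then $\mu^{[0,n]}(\gamma)$ is the probability $\Pi(\omega)$ of visiting the pins, multiplied by the bridge probabilities of the pieces between them. We take $\ln^+(\Pi(\omega)/\Pi(\omega'))$ as the additional cost. Absorb $\Pi(\omega')$ in $f$, and apply (\ref{boost}) to each subinterval with the rest of the configuration frozen. This gives (\ref{boost}) on $[0,n]$.

To estimate the additional cost, reveal the pins one at a time. Then $\Pi$ becomes a product of factors $\mu^{[a,b]}(\gamma_t)$, one for each pin. In such a factor, apply first the boosts lying in $[a,t]$, then those lying in $[t,b]$. We claim that, at each stage, $\ln^+$ of the ratio of the old value to the new one has mean at most $1$.

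Consider the second stage. Let $\nu$ be the marginal at time $t$ after the first stage. For a measure $\sigma$, let $R_\sigma$ be the law of the path $\tilde\gamma$ started from $\sigma$ at time $t$ and continued by the $\omega$-bridge to $(b,\gamma_b)$. The ratio in question is
$$\frac{R_\nu[F]}{R_{\gamma_t}[F]},\qquad F=\prod_{t\le u<b}\big(1+(e^{s_u}-1){\bf 1}\{\tilde\gamma_u=\gamma_u\}\big).$$
Expand $F$ and sort the terms by their first time $u$. The Markov property gives $R_\sigma[F]=1+\sum_uc_uR_\sigma(\tilde\gamma_u=\gamma_u)$, with $c_u\ge0$ not depending on $\sigma$. Whatever $s$ is, the ratio is therefore at most
$$1\vee\max_{t\le u<b}\frac{R_\nu(\tilde\gamma_u=\gamma_u)}{R_{\gamma_t}(\tilde\gamma_u=\gamma_u)}.$$
Condition on $\omega$, on the path outside $(t,b)$ and on the first stage. Then $\nu$ is fixed, and $\gamma|_{[t,b]}$ has law $R_{\gamma_t}$ by Proposition \ref{spine}a). The last quotient is a likelihood ratio on $\sigma(\gamma_u,\dots,\gamma_b)$, hence a supermartingale as $u$ decreases, with mean at most $1$. Its maximum exceeds $r$ with probability at most $1/r$, which proves the claim for the second stage. The first stage is identical, with time reversed. \qed

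{\it Proof of Proposition \ref{poly}:} We first fix the constants. Let $G=400/p_0$, and let $J$ be a power of $4$ exceeding $4e^G$ and $8/p_0^2$. The scales will be $k_i=(16J)^ik_0$. By Lemma \ref{middle} there is $h$, not depending on $k_0$, such that for large $N$ at least half of the indices $i<N$ satisfy
$$\hQ\big[|\ln\rho_{5k_i}-\Theta_{k_i}|\big]\le h .$$
We call them {\it good}. Choose $A\ge G$ such that
\begin{equation}\label{A}
A\ge200/p_0^2,\qquad h/A+4e^G(e^{-A}+h/A)\le p_0/4 .
\end{equation}
Finally take $\eta,t_0,k_0,\cG$ from Proposition \ref{spine}c), with $\e=1/A$.

{\it Construction.} We define boosts of length $k_i$ and cost $\Gamma_i$. A boost is {\it active} if $s\ne0$. At level $0$, we raise the weight at $(t_0,\gamma_{t_0})$ if $\cG$ occurs, and do nothing otherwise. Raising this weight can only increase $\mu^{[0,k_0]}(\gamma)$. So the ratio of Gaussian densities and Lemma \ref{ops}a) provide a cost $\Gamma_0\le C(1+|\omega_{t_0,\gamma_{t_0}}|)$, which is integrable by Proposition \ref{spine}b).

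Suppose that level $i$ is defined, and put $k=k_i$. Insert it in the middle of a {\it slot} of length $5k$. Let $\bar\Gamma$ be $\ln2$ plus the minimum of the resulting cost and of the repriced one. This is a cost by Lemma \ref{ops}, and $\hQ[\bar\Gamma]\le\hQ[\Gamma_i]+4+\ln2$. Let $\cD=\{\ln\rho'>\Theta_k+2A\}$, a set of configurations of the slot. Then
\begin{equation}\label{false}
\hQ(\cD)\le\hQ(\rho'>e^A\rho_{5k})+\hQ(\ln\rho_{5k}>\Theta_k+A)\le e^{-A}+h/A\quad\mbox{if $i$ is good.}
\end{equation}
Since $\Theta_k(\omega',\gamma)=\Theta_k(\omega,\gamma)$, we also have
\begin{equation}\label{detect}
\bar\Gamma>4A\quad\Longrightarrow\quad(\omega',\gamma)\in\cD\ \mbox{ or }\ \ln\rho_{5k}(\omega,\gamma)<\Theta_k-A .
\end{equation}
An active slot is {\it cheap} if $\bar\Gamma\le4A$, and {\it dear} otherwise.

Place $J$ non-overlapping slots in $[0,k_{i+1}]$, and pick two distinct ones $j,j'$ uniformly. If both are cheap, apply the boosts of both. Otherwise apply only that of $j$, and price it by mixing, with
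$$\pi_l=\frac1{2J}+\frac{{\bf 1}\{\mbox{slot $l$ is in }\cD\}}{2\max\{1,\ \mbox{number of slots in }\cD\}} .$$
By Lemma \ref{ops} this defines a boost, which is level $i+1$. Let $p_1$ be the probability that $j$ and $j'$ are both cheap. Let $p_2$ be the probability that $j$ is dear and $J\pi_j(\omega',\gamma)\ge e^G$. Collecting the costs, and using $J\pi_j\ge1/2$, we get
\begin{description}
\item[1)]\hspace{1cm}$\hQ[\Gamma_{i+1}]\le\hQ[\Gamma_i]+20+4Ap_1-Gp_2$.
\end{description}

{\it The gain.} Fix a final level $N$ and let $I=[0,k_N]$. The construction places $J^{N-i}$ intervals of level $i$ in $I$. For the boost $s$ of a uniformly chosen one, let
$$X_i=\sum_ts_t\,\mu^I(\gamma_t).$$
Following the first choices $j$ downwards leads to an interval of level $0$ which is uniform and independent of the configuration. The boost is active exactly when $\cG$ occurs on that interval, and then it raises the corresponding weight. Hence it is active with probability at least $p_0$, and it is active with $X_i<\eta$ with probability at most $1/A$.

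For $x,x'\ge0$, the quantity $\ln(\eta+x+x')-\frac12\ln(\eta+x)-\frac12\ln(\eta+x')$ is non-negative. It is at least $\ln\frac32>\frac25$ if $x,x'\ge\eta$. By the symmetry between $j$ and $j'$,
\begin{description}
\item[2)]\hspace{1cm}$\hQ[\ln(\eta+X_{i+1})]\ge\hQ[\ln(\eta+X_i)]+\frac25(p_1-2/A)$.
\end{description}
Put $\Phi_i=\hQ[\ln(\eta+X_i)-\Gamma_i/(20A)]$. By 1) and 2),
$$\Phi_{i+1}-\Phi_i\ge\frac{p_1}5+\frac{Gp_2}{20A}-\frac2A .$$
Suppose that $i$ is good. If a slot is cheap with probability at least $p_0/2$, then Jensen's inequality gives $p_1\ge p_0^2/4-1/J\ge p_0^2/8$. If not, it is dear with probability at least $p_0/2$. When $j$ is dear the other slots are unmodified. By (\ref{false}) and Markov's inequality, more than $Je^{-G}/4$ of them lie in $\cD$ with probability at most $4e^G(e^{-A}+h/A)$. Together with (\ref{detect}) and (\ref{A}), this gives $p_2\ge p_0/4$. In both cases $\Phi_{i+1}-\Phi_i\ge3/A$.

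It follows that $\Phi_N\ge N/(2A)-C$ for large $N$. Write $k=k_N$. Since $X_N\le k$ and $\Gamma_N\ge0$, we obtain
\begin{description}
\item[3)]\hspace{1cm}$\hQ[X_N]\ge k^c$ \ and \ $\hQ[\Gamma_N]\le C\ln k$.
\end{description}

{\it Conclusion.} Let $L=L((k,\gamma_k))$. By convexity, $L(\omega')\ge L(\omega)+X_N$. Thus (\ref{boost}) and Jensen's inequality give
$$(2k+1)^de^{k\ph(\kappa)}\ge\M_k[e^{\kappa L}]\ge\M_k[e^{\kappa L+\kappa X_N-\Gamma_N}]\ge\exp\hQ[\kappa L+\kappa X_N-\Gamma_N-\ln\rho_k].$$
By 3), (\ref{rho}) and Proposition \ref{spine}b), $k\ph(\kappa)\ge\kappa k^c-C\ln k$ for $\kappa\le1$. It remains to choose $N$ so that $k$ is of order $\kappa^{-2/c}$. \qed

\subsection{Large point-to-point partition functions}\label{s:good}

\begin{proposition}\label{good}
There are $c>0$ and $v_i\in\cC$ such that $\delta(v_i)\to\infty$ and $Q(L(v_i)\ge-\delta(v_i)/2)\ge c$.
\end{proposition}

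We cut paths into pieces according to the mean shortfall, as in Alexander's skeleton method \cite{Ale97}, and take fractional moments as in \cite{CV06,Lac10}. To keep the number of skeletons bounded without knowing the geometry of $\delta$, we use Ruzsa's covering argument \cite{TV06}.

Proof: Suppose the contrary. Then
\begin{equation}\label{rigid}
\lim_{\kappa\to0}\ \sup_{v\in\cC}\ Q\big(\kappa L(v)\ge1-\kappa\delta(v)/2\big)=0 .
\end{equation}
Indeed, the assumption covers the $v$ with large $\delta(v)$, and $Q[L(v)^+]\le\delta(v)$ covers the others.

{\it Choice of $\kappa$.} Let $\|v\|=\kappa\delta(v)+\ph(\kappa)n(v)$, which is subadditive, and let $V_\kappa(r)=\{v\in\cC;\|v\|\le r\}$. By the convexity of $\ph$, $V_\kappa(K)\subset V_{\kappa/K}(1)$ for $K\ge1$. The function $g(\kappa)=|V_\kappa(1)|/\ph(\kappa)$ is a product of two non-increasing factors, and $g(\kappa)\le\kappa^{-C_0}$ for small $\kappa$ by Proposition \ref{poly}. Put $b=4C_0$. For every $K\ge12$ there are then arbitrarily small $\kappa$ with $g(\kappa/K)\le K^bg(K\kappa)$, and hence with
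\begin{equation}\label{doubling}
|V_\kappa(K)|\le K^b|V_\kappa(1)|,\qquad\ph(2\kappa)\le K^b\ph(\kappa).
\end{equation}
We fix a large $K$, let $\kappa\to0$ along such values, and write $V(r)=V_\kappa(r)$, $\ph=\ph(\kappa)$. By (\ref{rigid}), (\ref{doubling}) and the Schwarz inequality,
\begin{description}
\item[1)]\hspace{1cm}$Q[e^{\kappa L(v)}]e^{-\ph n(v)/2}\le e^{1-\|v\|/2}+o(1)$, \ uniformly for $\ph n(v)\le K$.
\end{description}

{\it Cells.} Since $V(1)+V(1)\subset V(K)$, there is $v_0\in V(2)$ for which the set $E=V(1)\cap(v_0-V(1))$ satisfies $|E|\ge|V(1)|^2/|V(K)|\ge K^{-2b}|V(K)|$. Let $D=E-E$. As $E=v_0-E$, we have
$$v_0+D=v_0-D=E+E\subset V(2).$$
Choose a maximal set of {\it centers} $\xi\in\cC-\cC$ such that the sets $\xi+E$ are disjoint. By maximality, each $z\in\cC-\cC$ can be assigned a center $\xi(z)\in z+D$. The {\it cell} of $\xi$ is $\{z;\xi(z)=\xi\}$. Let $Y(\xi,\xi')$ be the sum of $e^{L(z,z')}$ over $z$ in the cell of $\xi$ and $z'\in z+\cC$ in the cell of $\xi'$. We claim that, if this sum is not empty,
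\begin{description}
\item[2)]\hspace{1cm}$Q[Y(\xi,\xi')^\kappa]\le8e^8\,Q[e^{\kappa L(\xi'-\xi+2v_0)}]$.
\end{description}
By Proposition \ref{poly}, $|D|^{2\kappa}\le2$ for small $\kappa$. So we may replace the sum by its largest term, at the price of a factor $2$. On the event that some $L(z,z')\ge r$, take the earliest such $z'$, with a fixed rule for ties. This choice does not involve the environment from the time of $z'$ on. Since $\xi'+v_0-z'\in V(2)$, we have $L(z',\xi'+v_0)\ge-4/\kappa$ with conditional probability at least $1/2$. Next take the latest $z$ in its cell with $L(z,\xi'+v_0)\ge r-4/\kappa$, and argue in the same way with $L(\xi-v_0,z)$. We get
$$Q\big(L(\xi-v_0,\xi'+v_0)\ge r-8/\kappa\big)\ge\tfrac14Q\big(\max L(z,z')\ge r\big),$$
and 2) follows by integration.

{\it Skeletons.} Cut a path from $0$ to $w\in\cC$ into pieces. A piece which starts at $z$ ends at the first point $z'$ for which
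$$u=\xi(z')-\xi(z)+2v_0\in V(2)+(z'-z)+V(2)$$
satisfies $\|u\|>K/2$. The last piece may be incomplete. A piece lasts at least $n(u)-4/\ph$ steps. For small $\kappa$ a single step belongs to $V(1)$, so that a comparison with the point preceding $z'$ gives $u+2v_0\in V(K/2+5)$. In particular $\ph n(u)\le K$, and $\xi(z')+E\subset\xi(z)-4v_0+V(K)$. Given $\xi(z)$, there are thus at most $|V(K)|/|E|\le K^{2b}$ possible centers $\xi(z')$.

Consider the contribution to $e^{L(w)}$ of the paths with given successive centers $\xi_0,\xi_1,\dots$. Its $\kappa$-th moment is at most $\prod_iQ[Y(\xi_{i-1},\xi_i)^\kappa]$. To see this, note that the contribution depends on a single $m_z$ as $a_0+\sum_ia_im_z$, where $a_i\ge0$ comes from the paths which use $m_z$ in their $i$-th piece. By concavity, the $\kappa$-th moment does not decrease if this is replaced by $a_0+\sum_ia_im_z^{(i)}$, with independent copies $m_z^{(i)}$. Doing so at every site gives each piece its own environment, and the bound follows.

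Now sum over the centers, using $(\sum a_i)^\kappa\le\sum a_i^\kappa$, 1) and 2). With $C_1$ a numerical constant and $C$ not depending on $w$,
$$Q[e^{\kappa L(w)}]e^{-\ph n(w)/2}\le C\sum_{l\ge0}\Big(C_1K^{2b}\big(e^{-K/4}+o(1)\big)\Big)^l .$$
For $K$ large and then $\kappa$ small, the left side is thus bounded in $w$. But $\ph>0$, so it exceeds $1$ for some $w$. By supermultiplicativity it is unbounded along the multiples of this $w$, a contradiction. \qed

\begin{lemma}\label{large}
For every $K$, $\ \inf_iQ(L(v_i)\ge K\delta(v_i))>0$.
\end{lemma}
Proof: Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality \cite{Ehr83} implies that $r\mapsto\Phi^{-1}(Q(F\le r))$ is concave whenever $F$ is a convex function of a Gaussian vector; see also \cite{PV18}. So $L(v_i)$ has the law of $f(\mathcal N)$, where $\mathcal N$ is standard normal and $f$ is convex and non-decreasing. Write $\delta=\delta(v_i)$. By Proposition \ref{good}, $f(a)\ge-\delta/2$ for some $a\ge0$ not depending on $i$. Let $s=f(a+1)-f(a)$. By convexity, $f(x)\ge-\delta/2-s(a-x)^+$, so that $\delta\le\delta/2+s(a+1)$. By convexity again,
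$$f(a+l)\ge-\frac\delta2+\frac{l\delta}{2(a+1)},\qquad l\ge1 .$$
This is at least $K\delta$ for some $l$ not depending on $i$. \qed

\subsection{Uniqueness of solutions}\label{s:uniq}

For a solution $U$ and $v=(n,y)\in\cC$, put
\begin{equation}\label{X}
X_U(v)=-\ln U(v)+\alpha\cdot y-n\Psi(\alpha).
\end{equation}
Since $\sum_xZ_{n,x}U(n,x)=1$, we have $X_U(v)\ge L(v)$. We call $U$ {\it admissible} if $Q[X_U(v)]\le\delta(v)$ for all $v\in\cC$. In that case $Q[X_U(v)^+]\le2\delta(v)$.

\begin{proposition}\label{uniq}
Any two admissible solutions coincide a.s. An admissible solution is a function of $\omega$, and has the property in Theorem \ref{main}c).
\end{proposition}
Proof: Fix $j\in\N^*$ and $K\ge4$. Let $v=(n,y)$ run through the sequence $(v_i)$, and write $\delta=\delta(v)$. Let $\mu^v$ be the polymer bridge from $0$ to $v$, and
$$\chi=1\wedge\exp\big((L(v)-K\delta)/\sqrt\delta\,\big).$$
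By Lemma \ref{large}, $Q[\chi]$ stays bounded away from $0$. For a path $\gamma$, let $\mathcal A(\gamma)$ be the set of paths which do not meet $\gamma$ at any time in $[j,n)$, and set
$$p_U=\sum_\gamma\mu^v(\gamma)\,\mu^U(\mathcal A(\gamma)).$$
The main point is the following, for admissible $U$:
\begin{description}
\item[1)]\hspace{1cm}$Q[\chi p_U]\le(4/K)Q[\chi]+o(1)$.
\end{description}
It is a positive temperature substitute for the van den Berg--Kesten inequality \cite{BK85}. The quantity $e^{X_U(v)}\mu^U(\mathcal A(\gamma))$ is a partition function over $\mathcal A(\gamma)$, with terminal weights $e^{\alpha\cdot y-n\Psi(\alpha)}U(n,\cdot)/U(v)$. Let $Y_\gamma$ be the same partition function, with the same terminal weights, but with $\omega_{t,\cdot}$ replaced by $0$ for $t<j$. With $R=\sum_{t<j}\max_{|x|\le t}|\omega_{t,x}|$, we have
$$Y_\gamma\le e^{X_U(v)+R},\qquad\mu^U(\mathcal A(\gamma))\le Y_\gamma\,e^{R-L(v)} .$$
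Fix $\gamma$. Condition on the terminal weights and on the environment along $\gamma$. The other variables $\omega_{t,x}$, $0\le t<n$, are still i.i.d., and $Y_\gamma$ is an increasing function of them. On the other hand, $\chi\mu^v(\gamma)$ is a decreasing function of them, because $\chi e^{-L(v)}$ decreases with $L(v)$ when $\delta\ge1$. Moreover, $Y_\gamma$ does not depend on the environment along $\gamma$, and $\chi\mu^v(\gamma)$ does not depend on the terminal weights. By the Harris inequality and Markov's inequality,
$$Q\big[\chi\mu^v(\gamma):Y_\gamma\ge e^{K\delta/2}\big]\le Q[\chi\mu^v(\gamma)]\,Q\big(Y_\gamma\ge e^{K\delta/2}\big)\le Q[\chi\mu^v(\gamma)]\,\frac{2\delta+Q[R]}{K\delta/2}.$$
If instead $Y_\gamma<e^{K\delta/2}$, then either $L(v)\le(K-1)\delta$ and $\chi\le e^{-\sqrt\delta}$, or $\mu^U(\mathcal A(\gamma))\le e^{R-\delta}$. Summing over $\gamma$ proves 1).

Let $\|\cdot\|_j$ be the total variation distance between the laws of the first $j$ steps. Take independent paths from $\mu^v$ and $\mu^{(n,x)}$. If they meet in $[j,n)$, exchange their portions before the first such meeting. This involution preserves the product measure. So $\|\mu^v-\mu^{(n,x)}\|_j$ is at most the probability that they do not meet in $[j,n)$. Averaging over $x$,
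\begin{description}
\item[2)]\hspace{1cm}$\displaystyle\|\mu^v-\mu^U\|_j\le\sum_x\mu^U(\gamma_n=x)\,\|\mu^v-\mu^{(n,x)}\|_j\le p_U$.
\end{description}
Next, for every fixed bounded random variable $T$,
\begin{description}
\item[3)]\hspace{1cm}$Q[\chi T]-Q[\chi]Q[T]\to0$.
\end{description}
Indeed, $Q[T|\omega]$ can be approximated in $L^1$ by functions of finitely many $\omega_z$. Setting these to $0$ changes $\chi$ by at most $\delta^{-1/2}\sum|\omega_z|$.

Let $U,U'$ be admissible and $T=\|\mu^U-\mu^{U'}\|_j$. By 2), $T\le p_U+p_{U'}$. Then 1) and 3) give $Q[T]\le8/K$. As $K$ is arbitrary, $T=0$ a.s. Since $U(j,x)=\mu^U(\gamma_j=x)/Z_{j,x}$, we conclude that $U=U'$. Taking for $U'$ a conditionally independent copy of $U$ given $\omega$, we see that $U$ is a function of $\omega$.

Finally, let $T_n=\sum_x\mu^U(\gamma_n=x)\|\mu^{(n,x)}-\mu^U\|_j$. This is the distance between the joint law of $(\gamma|_{[0,j]},\gamma_n)$ and the product of its marginals. It is non-increasing in $n\ge j$, by the Markov property. By 2), $T:=\lim_nT_n\le2p_U$, and so $T=0$ a.s.\ as before. Hence, for each $(j,x)\in\cC$, the law of $\gamma_n$ given $\gamma_j=x$ merges with its unconditional law. \qed

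\subsection{Proof of Theorem \ref{main}}

Call $\alpha$ {\it dual} to $\theta$ if $\Psi(\alpha)=\psi(\theta)+\alpha\cdot\theta$, that is, if $-\alpha$ is a supergradient of $\psi$ at $\theta$. Such an $\alpha$ satisfies (\ref{gap}). Otherwise the subgradient $\theta$ of $\Psi(\cdot)$ at $\alpha$ would equal $\nabla\lambda(\alpha)$, and we would get $\psi(\theta)=\lambda(\alpha)-\alpha\cdot\theta=\ln m-I_S(\theta)$.

Fix a dual $\alpha$. Let $U_t(z)=Z^\alpha(z,t)/Z^\alpha(0,t)$, and let $\tau$ be uniform on $\{1,\dots,T\}$ and independent of $\omega$. For $v=(n,y)$, define $X_{U_\tau}(v)$ by (\ref{X}), or as $L(v)$ if $\tau<n$. Then $X_{U_\tau}(v)\ge L(v)$, and
$$Q[X_{U_\tau}(v)]=\frac1T\sum_{t=n}^T\Big(Q[\ln Z^\alpha(0,t)-\ln Z^\alpha(0,t-n)]-n\Psi(\alpha)\Big)+o(1)\longrightarrow0 .$$
So the laws of $(\omega,\ln U_\tau)$ are tight as $T\to\infty$. Every limit point $U$ is a solution, and $\ell(v):=Q[X_U(v)]\le0$ by Fatou's lemma. By Proposition \ref{uniq}, all limit points are the same function of $\omega$. Therefore $U_\tau\to U$ in probability, which is equivalent to the convergence in b). Proposition \ref{uniq} also gives c), and the uniqueness in a).

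For $z\in\cC$, the field $U_t(z+\cdot)/U_t(z)$ equals $U_{t-n(z)}$ in the environment shifted by $z$. This gives the last assertion of a). It follows that $\ell$ is additive on $\cC$, hence the restriction of a linear form. From $\ell(v)\ge Q[L(v)]$ and Proposition \ref{psi}, along rational directions tending to $\theta$, we get $\ell(1,\theta)\ge\psi(\theta)+\alpha\cdot\theta-\Psi(\alpha)=0$. Since $\ell\le0$ on $\cC$ and $\theta$ is interior, $\ell=0$. This is (\ref{slope}).

It remains to see that there is only one dual $\alpha$. Let $\alpha_0,\alpha_1$ be dual, with solutions $U^0,U^1$. Their midpoint is dual as well, and $\Psi(\cdot)$ is affine between them. For an independent fair coin $\iota\in\{0,1\}$, both $U^\iota$ and $U^{1-\iota}$ are solutions satisfying (\ref{slope}) at the midpoint. They coincide, so $U^0=U^1$ and $\alpha_0=\alpha_1$. Hence $\psi$ is differentiable at $\theta$. \qed

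\subsection{Proof of Theorem \ref{KS}}

Take $\theta=\alpha=0$, and let $U$ be given by Theorem \ref{main}. We treat the two ratios together. Let $Z(z,t)$ stand either for $Z^0(z,t)$, or for $Z(z,(t,0))$ with $t$ restricted to even values. Put $U_t(z)=Z(z,t)/Z(0,t)$, and let $\tau$ be uniform among the allowed $t\le T$. Probabilities below include $\tau$. We first claim that
\begin{description}
\item[1)]\hspace{1cm}$U_\tau(z)\to U(z)$ in probability as $T\to\infty$, for all $z\in\cC$.
\end{description}
Only the second case is new. For $v=(n,y)$ and $w=(2n,0)$, superadditivity gives
$$L(v)\le X_{U_t}(v)\le X_{U_t}(w)-L(v,w),\qquad t\ge2n .$$
The mean of $X_{U_\tau}(w)$ tends to $0$ by telescoping, and $-Q[L(v,w)]\le\delta(v)$ by reflection. So the laws are tight and all limit points are admissible. Proposition \ref{uniq} yields 1).

Next we show that
\begin{description}
\item[2)]\hspace{1cm}$\displaystyle\lim_{s\to\infty}\limsup_{T\to\infty}Q\Big(\max_{y:(u,y)\in\cC}U_\tau(u,y)>e^{-\Psi u/2}\mbox{ for some }u\in[s,\tau]\Big)=0$.
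\end{description}
By Theorem \ref{main}, $\nabla\psi(0)=0$. Choose $J\ge2$ with $\Psi-\psi(\theta)\le\Psi|\theta|/8$ for $|\theta|\le1/J$. Fix an even $n$, and let $k=k(u)$ be the least multiple of $n$ above $Ju$. By Proposition \ref{psi}, Gaussian concentration and the Borel--Cantelli lemma, a.s.\ for all large $u$ and all $(u,y)\in\cC$,
$$\ln Z((-k,0),(u,y))\ge(k+u)\Psi-u\Psi/4 .$$
Let $A_{t,k}=\ln Z((-k,0),t)-\ln Z(0,t)-k\Psi$. By superadditivity, $U_t(u,y)\le\exp(A_{t,k}-3u\Psi/4)$ for these $u$. As $k\le2Ju$ for large $u$, it suffices to bound the probability that $A_{\tau,k}>\e k$ for some multiple $k\le2JT$ of $n$, where $\e=\Psi/(8J)$.

Put $a_t=\ln Z((-t,0),0)-t\Psi$. For each $t$, the family $(A_{t,k})_k$ has the law of $(a_{t+k}-a_t)_k$. By the discrete maximal inequality, applied in each residue class modulo $n$, the number of $t\le T$ with $a_{t+k}-a_t>\e k$ for some such $k$ is at most
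$$\frac1{\e n}\sum_{t\le3JT}(a_{t+n}-a_t)^+ .$$
Now $Q[(a_{t+n}-a_t)^-]\le\delta((n,0))$ and $Q[a_t]=o(t)$. So the probability in question is at most $C\delta((n,0))/n+o(1)$ as $T\to\infty$, with $C$ not depending on $n$. Since $\delta((n,0))=o(n)$, this proves 2).

For fixed $t$, the sequence $N_u^t=\sum_x|B_{u,x}|U_t(u,x)$, $u\le t$, is a $P^{\bf q}$-martingale with mean one, and $N_t^t$ is the ratio we are studying. Let $b_u=\max_{|x|\le u}m^{(2)}_{u,x}/m_{u,x}$. By the moment assumption and the Borel--Cantelli lemma, $b_u\le e^{o(u)}$ a.s. The particles reproduce independently, and $\sum_yZ_{u+1,y}U_t(u+1,y)=1$. Therefore
\begin{equation}\label{var}
P^{\bf q}[(N^t_{u+1}-N^t_u)^2]\le\sum_xZ_{u,x}\frac{m^{(2)}_{u,x}}{2d}\sum_{|e|=1}U_t(u+1,x+e)^2\le b_u\max_yU_t(u+1,y).
\end{equation}
The same bound holds, with $U$ in place of $U_t$, for the martingale $W_u=\sum_x|B_{u,x}|U(u,x)$. By 1) and 2), a.s.\ $\max_yU(u,y)\le e^{-\Psi u/2}$ for large $u$. So $W_u$ converges, a.s.\ and in $L^2(P^{\bf q})$, to a limit $W$ with $P^{\bf q}[W]=1$.

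By 1), $N_s^\tau\to W_s$ in probability for fixed $s$. By 2) and (\ref{var}), $N^\tau_\tau-N^\tau_s\to0$ in probability when $T\to\infty$ and then $s\to\infty$. Thus $N_\tau^\tau\to W$ in probability. All these variables are non-negative with mean one, so the convergence holds in $L^1$. This proves a).

Finally, the descendants of a particle at $(s,x)$ contribute $U(s,x)W'$ to $W$. By Theorem \ref{main}a), $W'$ has the $P$-law of $W$, and it is independent of the $\sigma$-field $\mathcal F_s$ generated by the environment and the dynamics before time $s$. Hence $P(W>0|\mathcal F_s)\ge P(W>0)>0$ on $\{B_s\ne\emptyset\}$. By L\'evy's zero-one law, $W>0$ a.s.\ on survival. The converse inclusion is clear. \qed

\section{Appendix}

\subsection{Proof of Proposition \ref{spine}}

Let $F_N=Q[\ln Z^\alpha(0,N)]$. Since $F_N/N\to\Psi(\alpha)$, we may let $N\to\infty$ along a sequence with $F_N-F_{N-1}\le\Psi(\alpha)+o(1)$. Sample $\omega$ from $Q$, and then $\gamma$ from $\mu_N^\alpha$. Let $\pi_t$ be the $\mu_N^\alpha$-probability of visiting $(t,\gamma_t)$. We first show that, for large $N$,
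\begin{description}
\item[1)]\hspace{1cm}the mean of $\pi_t$ is at least $c_0>0$, for all $0\le t<N$.
\end{description}
Let $Z^\circ$ be the partition function $Z^\alpha(0,N)$ with all $m_{t,x}$, $x\in\Z^d$, replaced by $m$. Let $\nu$ be the corresponding marginal at time $t$. Then
$$Z^\circ=\frac m{2d}\sum_{|e|=1}\sum_xZ_{t,x}Z^\alpha((t+1,x+e),N),$$
and the inner sum has the law of $e^{\alpha\cdot e}Z^\alpha(0,N-1)$. By the concavity of the logarithm, $Q[\ln Z^\circ]\ge\lambda(\alpha)+F_{N-1}$. Put $\zeta_x=m_{t,x}/m$ and $r=Z^\alpha(0,N)/Z^\circ=\sum_x\nu(x)\zeta_x$. The $\zeta_x$ are independent of $\nu$, and $Q[r^{-2}]\le Q[\zeta_0^{-2}]$. By (\ref{gap}) and the Schwarz inequality,
$$c\le Q[-\ln r]\le Q[|r-1|/r]\le C\,Q\Big[\sum_x\nu(x)^2\Big]^{1/2}.$$
The mean of $\pi_t$ is $Q[\sum_x\nu(x)^2\zeta_x^2/r^2]$, and $Q[\zeta_x^2/r^2|\nu]\ge Q[r/\zeta_x|\nu]^{-2}\ge c$. This proves 1).

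Now fix $n$ and a residue modulo $n$. Let $\sigma$ be the list of positions of $\gamma$ at the times with this residue and at time $N$. Its entropy is at most $h_N=(N/n+2)\,d\ln(2n+1)$. The mean relative entropy, with respect to $Q$, of the law of $\omega$ given $\sigma$ is the mutual information of $\omega$ and $\sigma$, so it is at most $h_N$. For fixed $\sigma$, the recentered slabs of length $n$ are independent under $Q$. Hence their mean relative entropies add up to at most $h_N$.

Similarly, $\ln Z^\alpha(0,N)-N\Psi(\alpha)$ equals the sum of $L$ over consecutive points of $\sigma$, minus $\ln\mu_N^\alpha(\sigma)$. So this sum has mean at least $-h_N-o(N)$, and the two incomplete slabs contribute $o(N)$.

Average over the slabs and the residues. Seen from $(t,\gamma_t)$ with $t$ uniform in $[0,N-n]$, the next slab has relative entropy at most $d\ln(2n+1)+o(1)$, and the mean of $L$ across it is at least $-d\ln(2n+1)-o(1)$.

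These entropy bounds make the laws of $(\omega,\gamma,\pi_t)$, seen from $(t,\gamma_t)$ with $t$ uniform, tight. Let $\hQ$ be a limit point. It is invariant. Property a) passes to the limit because $\mu^{[a,b]}$ is continuous in $\omega$. Property b) follows from the lower semicontinuity of relative entropy, and from the uniform integrability of $L$ given by the entropy bound and the Gaussian tails.

For c), let $I\ni t$. Given $\omega$ and the endpoints of $\gamma|_I$, the mean of $\pi_t{\bf 1}\{\mu^I(\gamma_t)<\eta\}$ is at most $\eta\sum_x\mu_N^\alpha(\gamma_t=x)=\eta$. Thus $\hQ[\pi_0:\mu^I(\gamma_0)<\eta]\le\eta$ for all $I\ni0$. By 1), the event $\cG_\infty=\{\hQ[\pi_0|\omega,\gamma]\ge c_0/2\}$ has probability at least $c_0/2$, and
$$\hQ\big(\cG_\infty,\ \mu^I(\gamma_0)<\eta\big)\le2\eta/c_0 .$$
Take $\eta$ small, approximate $\cG_\infty$ by an event of the configuration on $[-t_0,t_0]$, and shift time by $t_0$. This gives c), with $p_0=c_0/4$. \qed

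\subsection{Proof of Lemma \ref{middle}}

For $a\le j\le b$, let $\mathcal X_{a,j,b}$ consist of the path on $[a,j]$ and the environment on $[a,b)$, both seen from $(a,\gamma_a)$. Let $f_{j,b}$ be the density of $\mathcal X_{0,j,b}$ with respect to the product of counting measure and $Q$. Let $w_{a,j,b}$ be the conditional probability of the realized value of $\gamma_b-\gamma_j$, given $\mathcal X_{a,j,b}$. Define
\begin{align*}
H_1(l,n)&=\hQ[\ln(f_{l,l+n}/f_{l,l})],&H_2(l,n)&=-\hQ[\ln\mu^{[0,l+n]}(\gamma_l)],\\
H_3(l,n)&=I(\mathcal X_{0,l,l}\,;\mathcal X_{l,l+n,l+n}),&H_4(l,n)&=-\hQ[\ln w_{0,l,l+n}],
\end{align*}
where $I$ denotes mutual information. All four are non-negative. The first is the relative entropy of a slab of length $n$ given a past of length $l$, and $H_2,H_4$ are conditional entropies. By invariance and Proposition \ref{spine}a), $H_1,H_2,H_3$ are non-decreasing in each variable. The chain rule for mutual information gives
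\begin{equation}\label{chain}
0\le H_4(l,n)-H_4(l',n)\le H_3(l',n)-H_3(l,n),\qquad l\le l' .
\end{equation}

Each $H_i(l,n)$ is at most $C\ln(l+n)$. This is clear for $H_2$ and $H_4$. By Proposition \ref{spine}a), the conditioning on the path in $H_1$ may be reduced to conditioning on $\gamma_l$. So $H_1$ is at most the relative entropy of the slab $[0,l+n)$ plus the entropy of $\gamma_l$. Finally, $H_3\le H_1+d\ln(2n+1)$. We put
$$H(k)=(H_1+H_2+3H_3+H_4)(k,k).$$

By Proposition \ref{spine}a), $f_{5k,5k}=f_{k,5k}\,w_{0,k,5k}\,\mu^{[k,5k]}(\gamma)$. We also have
$$\mu^{[0,5k]}(\gamma)=\mu^{[0,k]}(\gamma)\,\mu^{[0,5k]}(\gamma_k)\,\mu^{[k,5k]}(\gamma).$$
Therefore
$$\rho_{5k}=\frac{f_{k,5k}\,w_{0,k,5k}}{\mu^{[0,k]}(\gamma)\,\mu^{[0,5k]}(\gamma_k)} .$$
Define
$$\Theta_k=\ln\frac{f_{k,2k}\,w_{3k,4k,5k}}{\mu^{[0,k]}(\gamma)\,\mu^{[0,2k]}(\gamma_k)},$$
which does not depend on the environment on $[2k,3k)$. Then $\ln\rho_{5k}-\Theta_k=Y_1+Y_2+Y_3-Y_4$, where
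$$Y_1=\ln\frac{f_{k,5k}}{f_{k,2k}},\quad Y_2=\ln\frac{\mu^{[0,2k]}(\gamma_k)}{\mu^{[0,5k]}(\gamma_k)},\quad Y_3=\ln\frac{w_{0,4k,5k}}{w_{3k,4k,5k}},\quad Y_4=\ln\frac{w_{0,4k,5k}}{w_{0,k,5k}} .$$
Each $Y_i$ is the log-likelihood ratio of a true (conditional) law against another probability. So $\hQ[e^{-Y_i}]\le1$, whence $\hQ[Y_i]\ge0$ and $\hQ[|Y_i|]\le\hQ[Y_i]+2$. For $i=1,2$,
$$\hQ[Y_i]=H_i(k,4k)-H_i(k,k)\le H_i(4k,4k)-H_i(k,k).$$
By (\ref{chain}),
\begin{align*}
\hQ[Y_3+Y_4]&=H_4(k,k)+H_4(k,4k)-2H_4(4k,k)\\
&\le H_4(4k,4k)-H_4(k,k)+3\big(H_3(4k,4k)-H_3(k,k)\big).
\end{align*}
Thus $0\le\sum_i\hQ[Y_i]\le H(4k)-H(k)$, and the lemma follows. \qed

\end{document}
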